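\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\mathrm{e}}

\title{Embedded eigenvalues of nonlinear Schr\"odinger ground states:\\ projective tracking through the soliton core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This work concerns the conjecture of Erdo\u{g}an and Schlag that the nonlinear Schr\"odinger equation, linearized at a ground state, has no eigenvalues in the interior of its essential spectrum. The conjecture is known in one dimension and for the cubic equation in three dimensions. We prove it in every dimension $d\geq2$ for every focusing nonlinearity, and in particular for all energy-subcritical powers. For power nonlinearities we also allow a monotone radial potential. The solutions of the eigenvalue equation which decay at infinity form a line, which we track to the origin in projective coordinates. For non-radial harmonics this line stays in a trapping region. For radial functions it can leave that region and rotate. The Morse index limits the rotation, and a weighted mass of the solution stays positive throughout. We then show that some condition on the nonlinearity is needed. In every dimension $d\geq 2$ we construct a smooth non-monotone nonlinearity with a positive, radially decreasing, nondegenerate solution of Morse index one whose linearization has an embedded eigenvalue. No computer assistance is used.
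\end{abstract}

\section{Introduction}

Solitary waves organize the long-time dynamics of many dispersive media, including optical beams, plasmas, and Bose--Einstein condensates. A perturbed solitary wave relaxes by radiating the perturbation to infinity. One therefore needs to know whether the wave supports localized oscillations which do not radiate. An oscillation whose frequency lies in the band of freely propagating waves is expected to leak away. If it does not, its frequency is an embedded eigenvalue of the linearized equation.

The absence of such eigenvalues is a standard hypothesis in work on asymptotic stability, stable manifolds, and dispersive estimates for solitons; see for example \cite{BP,Cu,RSS,ES,Sch}. It is hard to verify, because the linearization is a non-self-adjoint system and the soliton is rarely explicit.

\paragraph{Model equation}
We consider
\begin{equation}\label{e:nls}
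i\Psi_t+\Delta\Psi-V\Psi+F(|\Psi|^2)\Psi=0,\qquad x\in\R^d,\quad d\geq2.
\end{equation}
Throughout, $F\in C([0,\infty))\cap C^1((0,\infty))$ is real and satisfies $|F(t)|+|tF'(t)|=O(t^\sigma)$ as $t\to0$, for some $\sigma>0$. The main case is $V=0$. More generally, $V\in C^1(\R^d)$ is a real function of $r=|x|$ with $V'(r)\geq0$ and $\int_0^\infty|V|\,dr<\infty$. Standing waves $\re^{i\mu t}Q(x)$ with $\mu>0$ solve
\begin{equation}\label{e:Q}
-\Delta Q+(\mu+V)Q=F(Q^2)Q .
\end{equation}
Writing $\Psi=\re^{i\mu t}(Q+f+ig)$ and linearizing gives $i\partial_t(f,ig)^T=\cH(f,ig)^T$, where
\begin{equation}\label{e:H}
\cH=\begin{pmatrix}0&L_-\\L_+&0\end{pmatrix},\qquad
\begin{aligned}
L_-&=-\Delta+P_-,& P_-&=\mu+V-F(Q^2),\\
L_+&=-\Delta+P_+,& P_+&=P_--2Q^2F'(Q^2).
\end{aligned}
\end{equation}
The operator $\cH$ acts on $L^2(\R^d)^2$ with domain $H^2(\R^d)^2$. Its essential spectrum is $(-\infty,-\mu]\cup[\mu,\infty)$. An \emph{embedded eigenvalue} is a real eigenvalue $\lambda$ with $|\lambda|>\mu$.

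By a \emph{ground state} we mean a radial $C^2$ solution of \eqref{e:Q} such that
\begin{equation}\label{e:gs}
\begin{gathered}
Q>0,\qquad Q'<0\ \text{ for } r>0,\qquad Q(\infty)=0,\\
L_+\text{ has at most one negative eigenvalue, counted with multiplicity.}
\end{gathered}
\end{equation}
The usual constructions obtain $Q$ by minimizing under a single constraint \cite{BL,W}. This makes $L_+$ nonnegative on a hyperplane, and so gives the condition on the Morse index in the second line.

\subsection{Embedded eigenvalues: phenomena and earlier work}

Far from the soliton, the eigenvalue equation with $|\lambda|>\mu$ splits into two channels. One is oscillatory, and the other is evanescent with rate $\sqrt{\mu+|\lambda|}$. The soliton creates a potential well in the evanescent channel, which may carry a bound state. That state becomes an embedded eigenvalue if its coupling to the oscillatory channel cancels exactly. Such cancellations do occur for general matrix Schr\"odinger operators \cite{KS}, so a proof of absence must use the equation for $Q$. The problem is stated in \cite{ES,CGNT}, and Erdo\u{g}an and Schlag \cite{ES} conjectured that ground states have no embedded eigenvalues; see also the account in \cite{CGP}.

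In one dimension, power nonlinearities were treated by Perelman \cite{P} and by Krieger and Schlag \cite{KS}, using the explicit soliton. Collot, Germain, and Pacherie \cite{CGP} then proved the one-dimensional conjecture without any monotonicity condition on $F$. Their argument uses that $Q$ and $-Q'$ are positive solutions of $L_-f=0$ and $L_+f=0$ on a half-line. For $d\geq2$, the function $-Q'$ belongs to the first spherical harmonic, and the radial equation $L_+f=0$ has no positive solution when $V=0$. Marzuola and Simpson \cite{MS} and Asad and Simpson \cite{AS} gave numerically assisted proofs for particular nonlinearities and dimensions. Li and Yang \cite{LY} settled the cubic equation in $\R^3$. We are not aware of an earlier result covering all powers in any dimension $d\geq2$, nor of a counterexample.

\subsection{Main result for focusing nonlinearities}

\begin{Theorem}\label{t:1}
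Let $d\geq2$ and let $Q$ be a ground state. Assume one of the following:
\begin{enumerate}
\item[(a)] $V=0$, and $t\mapsto\max\{F(t),\mu\}$ is nondecreasing on $(0,Q(0)^2]$;
\item[(b)] $t\mapsto\max\{tF'(t),0\}$ is nondecreasing on $(0,Q(0)^2]$.
\end{enumerate}
Then $\cH$ has no eigenvalue in $(-\infty,-\mu)\cup(\mu,\infty)$.
\end{Theorem}

No symmetry is imposed on the eigenfunction. Condition (a) holds for every focusing nonlinearity, meaning $F'\geq0$. Examples are sums of powers with positive coefficients and the saturable nonlinearity $t/(1+t)$. It also holds for $F(t)=t^b-t^a$ with $0<a<b$. Condition (b) holds for focusing and defocusing powers, with any potential $V$ as above. For a pure power with $V=0$, the positive radial solution is unique and satisfies \eqref{e:gs} \cite{K,W,CGNT}. This gives the following.

\begin{Corollary}\label{c:power}
Let $d\geq2$ and $1<p<\frac{d+2}{d-2}$, where the upper bound is $\infty$ for $d=2$. The linearization of $i\Psi_t+\Delta\Psi+|\Psi|^{p-1}\Psi=0$ at its ground state has no embedded eigenvalues.
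\end{Corollary}

Our argument has parallels with the study of fronts behind a parameter ramp by Goh, Kaper, Scheel, and Vo \cite{GKSV}. They follow a distinguished line of solutions of a linearized equation in projective coordinates, and they continue past the fold at which that line starts to rotate. They also use that the derivative of a monotone profile in a monotone ramp solves the linearized equation with a forcing of one sign.

Here the radius plays the role of time, the soliton and $V$ supply the ramp, and the distinguished line consists of the solutions which decay at infinity. For non-radial harmonics, the derivative $-Q'$ yields a trapping region. For radial functions the line can escape and rotate, and we follow it through the rotation. Our ramp is not slow, so the Airy asymptotics of \cite{GKSV} are unavailable. We use a count of turns, which comes from the Morse index, and an integral inequality for a single turn (Proposition \ref{p:mass}). That inequality is the main new step.

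\begin{Remark}
For $V=0$, the trapping argument for non-radial harmonics is the positivity argument of \cite{CGP}, written in other coordinates. The use of $Q$ and $rQ'$ as comparison functions against a solution with one sign change comes from the theory of uniqueness and nondegeneracy of ground states \cite{K,CGNT}.
\end{Remark}

\subsection{Existence result for non-monotone nonlinearities}

The proof of Theorem \ref{t:1} shows that one component of the decaying solution may change sign in the core, but that its negative part is too small to cancel its positive part. A very flat cap on top of the soliton amplifies the negative part. We show that this can produce exact cancellation without raising the Morse index.

\begin{Theorem}\label{t:2}
Let $d\geq2$ and $V=0$. There exist $F\in C_c^\infty((0,\infty))$, $\mu>0$, and a smooth, exponentially decaying ground state $Q$ with the following properties. The operator $L_+$ has exactly one negative eigenvalue, $\ker L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}$, and $\pm2\mu$ are eigenvalues of $\cH$.
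\end{Theorem}

Thus the theorem of \cite{CGP}, which allows an arbitrary nonlinearity, fails in every higher dimension, even for nondegenerate solutions of Morse index one. We do not claim that the solution in Theorem \ref{t:2} has least action among all solutions.

\subsection{Outline}

Section \ref{s:setup} introduces the projective coordinates and treats the non-radial harmonics. Section \ref{s:zero} studies the radial dynamics at $\lambda=0$, and Section \ref{s:track} completes the proof of Theorem \ref{t:1}. For Theorem \ref{t:2}, we construct an outer profile in Section \ref{s:outer}, match it to a cap in a rescaling chart in Section \ref{s:match}, and compute the Morse index in Section \ref{s:index}. Section \ref{s:disc} lists consequences and open questions. Appendix \ref{a:origin} contains a standard estimate near $r=0$.

\section{Setup for the eigenvalue problem}\label{s:setup}

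For functions of $r$ we write $\Delta f=f''+\frac{d-1}{r}f'$, and we use the Wronskian
\begin{equation}\label{e:wr}
[f,g]=r^{d-1}(fg'-f'g),\qquad [f,g]'=r^{d-1}(f\Delta g-g\Delta f).
\end{equation}
Where $f\neq0$, we have $[f,g]=r^{d-1}f^2(g/f)'$.

Set $w=-Q'>0$. Since $P_-\to\mu>0$, the functions $Q$, $w$, and $w'$ decay exponentially. Hence $P_\pm$ are bounded and continuous, and $P_\pm-\mu\in L^1(0,\infty)$. Equation \eqref{e:Q} and its derivative read
\begin{equation}\label{e:Qw}
\Delta Q=P_-Q,\qquad \Delta w=\Big(P_++\frac{d-1}{r^2}\Big)w-V'Q .
\end{equation}

The map $(u,v)\mapsto(u,-v)$ reverses the sign of an eigenvalue of $\cH$. It therefore suffices to study the eigenvalue $-\lambda$ with $\lambda>\mu$. Projecting onto a spherical harmonic of degree $\ell$ gives
\begin{equation}\label{e:ev}
\Delta u=\Big(P_++\frac{c_\ell}{r^2}\Big)u+\lambda v,\qquad
\Delta v=\Big(P_-+\frac{c_\ell}{r^2}\Big)v+\lambda u,\qquad c_\ell=\ell(\ell+d-2).
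\end{equation}
Eigenfunctions of $\cH$ are $C^1$ on $\R^d$ by elliptic regularity. An embedded eigenvalue thus yields, for some $\ell\geq0$, a nonzero real solution of \eqref{e:ev} in $L^2(r^{d-1}dr)$ for which $v$ and $v'$ are bounded near $0$. In particular,
\begin{equation}\label{e:reg}
\lim_{r\to0}[Q,v](r)=0 .
\end{equation}

\subsection{The decaying line}

\begin{Lemma}\label{l:inf}
Let $\lambda>\mu$ and $\nu=\sqrt{\mu+\lambda}$. The solutions of \eqref{e:ev} in $L^2((1,\infty),r^{d-1}dr)$ are the multiples of one solution, which satisfies
\begin{equation}\label{e:asym}
r^{(d-1)/2}\re^{\nu r}(u,v,u',v')\to(1,1,-\nu,-\nu),\qquad r\to\infty .
\end{equation}
The equation $\Delta k=P_+k$ has solutions $k_\pm$ with $r^{(d-1)/2}\re^{\mp\sqrt\mu\,r}(k_\pm,k_\pm')\to(1,\pm\sqrt\mu)$.
\end{Lemma}

\begin{proof}
The functions $r^{(d-1)/2}(u\pm v)$ and their derivatives solve a first-order system whose matrix is a constant plus a term in $L^1(1,\infty)$. The constant matrix has the simple eigenvalues $\pm\nu$ and $\pm i\sqrt{\lambda-\mu}$. By Levinson's theorem \cite[Ch.~3, Thm.~8.1]{CL}, such a system has a basis of solutions asymptotic to the exponential solutions of the constant system. A linear combination is square integrable only if it involves the exponent $-\nu$ alone. The second statement follows from the same theorem.
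\end{proof}

We call a positive multiple of the solution \eqref{e:asym} \emph{the decaying solution}. To prove Theorem \ref{t:1}, we show that it violates \eqref{e:reg} for every $\ell$.

\subsection{Projective coordinates and a trapping region}

The decaying solution defines a trajectory in $\R P^3$. On the chart $uv\neq0$ we measure its slopes against those of $w$ and $Q$:
\[
\alpha=\frac uv,\qquad
\xi_+=\frac{u'}u-\frac{w'}w=\frac{[w,u]}{r^{d-1}wu},\qquad
\xi_-=\frac{v'}v-\frac{Q'}Q=\frac{[Q,v]}{r^{d-1}Qv}.
\]
By \eqref{e:Qw} and \eqref{e:ev}, the numerators satisfy
\begin{align}
[w,u]'&=r^{d-1}\Big(\frac{c_\ell-(d-1)}{r^2}\,wu+V'Qu+\lambda wv\Big),\label{e:wu}\\
[Q,v]'&=r^{d-1}\Big(\frac{c_\ell}{r^2}\,Qv+\lambda Qu\Big).\label{e:Qv}
\end{align}
Equivalently, $\xi_\pm$ solve the Riccati equations
\begin{align*}
\xi_+'&=-\xi_+^2-\Big(\frac{2w'}{w}+\frac{d-1}r\Big)\xi_++\frac{c_\ell-(d-1)}{r^2}+\frac{V'Q}{w}+\frac\lambda\alpha,\\
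\xi_-'&=-\xi_-^2-\Big(\frac{2Q'}{Q}+\frac{d-1}r\Big)\xi_-+\frac{c_\ell}{r^2}+\lambda\alpha .
\end{align*}
Let $\mathcal T=\{\alpha>0,\ \xi_+<0,\ \xi_-<0\}$. For $\ell\geq1$ we have $c_\ell\geq d-1$, and the flow with decreasing $r$ points into $\mathcal T$ on the faces $\xi_\pm=0$.

\begin{Proposition}\label{p:nonrad}
Let $\ell\geq1$ and $\lambda>\mu$. The decaying solution lies in $\mathcal T$ for all $r>0$, and it violates \eqref{e:reg}.
\end{Proposition}

\begin{proof}
Let $(r_1,\infty)$ be the maximal interval on which $u>0$ and $v>0$. There, the right sides of \eqref{e:wu} and \eqref{e:Qv} are positive. Both Wronskians vanish at infinity, so both are negative on $(r_1,\infty)$. Thus the trajectory lies in $\mathcal T$, and $u/w$ and $v/Q$ are positive and decreasing. If $r_1>0$, it follows that $u(r_1)>0$ and $v(r_1)>0$, which contradicts maximality. Hence $r_1=0$, and $[Q,v](r)\leq[Q,v](1)<0$ for $r\leq1$.
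\end{proof}

For $\ell=0$, the term $-(d-1)/r^2$ allows the trajectory to cross the face $\xi_+=0$. The coordinate $\xi_+$ may then blow up, which means that $u$ changes sign. We must follow the trajectory beyond this point.

\section{The $\lambda=0$ dynamics}\label{s:zero}

From now on $\ell=0$. At $\lambda=0$ the first equation in \eqref{e:ev} decouples:
\begin{equation}\label{e:k}
\Delta k=P_+k,\qquad\text{or}\qquad \xi'=-\xi^2-\frac{d-1}r\,\xi+P_+\quad\text{for }\xi=\frac{k'}k .
\end{equation}
With $r$ frozen, the Riccati equation has two equilibria for large $r$. They collide in a fold where $P_+=-(d-1)^2/(4r^2)$, and beyond the fold $\xi$ rotates around $\R P^1$. Each passage through $\xi=\infty$ is a simple zero of $k$.

Let $z$ be the regular solution of \eqref{e:k}, with $z(0)=1$ and $z'(0)=0$. Since $0$ lies below the essential spectrum of $L_+$, Sturm's oscillation theorem \cite[Ch.~14]{We} gives
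\begin{equation}\label{e:sturm}
\#\{\text{zeros of $z$ in }(0,\infty)\}=\#\{\text{negative eigenvalues of $L_+$ on radial functions}\}.
\end{equation}
For $R>0$, let $k_R$ be the solution of \eqref{e:k} with
\[
k_R(R)=0,\qquad R^{d-1}k_R'(R)=-1 .
\]
It is positive immediately to the left of $R$.

\begin{Lemma}[At most one turn]\label{l:turn}
The function $k_R$ has at most one zero in $(0,R)$. If it has one, then $z(R)<0$.
\end{Lemma}

\begin{proof}
By \eqref{e:gs} and \eqref{e:sturm}, $z$ has at most one zero. If $k_R$ has a zero in $(0,R)$, it has two zeros in $(0,R]$ and so is not a multiple of $z$. By Sturm separation, $z$ then vanishes strictly between any two zeros of $k_R$. Both claims follow.
\end{proof}

The hypotheses on $F$ enter only through the next lemma. We write $h_+=\max\{h,0\}$.

\begin{Lemma}\label{l:phi}
Under (a) or (b), there are $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$ and $h\in C([0,\infty))$ such that
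\begin{equation}\label{e:phi}
\varphi>0\text{ on }(0,\infty),\qquad \Delta\varphi=P_+\varphi+hQ,\qquad h_+\text{ is nonincreasing.}
\end{equation}
\end{Lemma}

\begin{proof}
In case (a), take $\varphi=rw$. By \eqref{e:Qw},
\[
\Delta(rw)-P_+rw=2\Big(w'+\frac{d-1}rw\Big)=-2\Delta Q,
\]
so $h=2(F(Q^2)-\mu)$. In case (b), take $\varphi=Q$, so $h=2Q^2F'(Q^2)$. In both cases $h_+$ is nonincreasing because $Q$ is decreasing.
\end{proof}

\begin{Proposition}[Positive mass through the turn]\label{p:mass}
Under (a) or (b),
\[
m(r,R):=\int_r^Rk_R(s)\,Q(s)\,s^{d-1}ds>0\qquad\text{for all }0\leq r<R .
\]
\end{Proposition}

\begin{proof}
Write $k=k_R$. The integral converges at $0$ by Lemma \ref{l:origin}. If $k>0$ on $(0,R)$, there is nothing to prove. Otherwise, Lemma \ref{l:turn} gives $\rho\in(0,R)$ such that
\[
k<0\text{ on }(0,\rho),\qquad k>0\text{ on }(\rho,R),\qquad z(R)<0 .
\]
Then $m(r,R)>0$ for $\rho\leq r<R$, and $m(r,R)\geq m(0,R)$ for $r<\rho$. It remains to show that $m(0,R)>0$.

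By \eqref{e:phi}, we have $[k,\varphi]'=s^{d-1}khQ$. Integrating over $(\rho,R)$ gives
\[
\int_\rho^RkhQ\,s^{d-1}ds=\varphi(R)+\rho^{d-1}k'(\rho)\varphi(\rho)>0 .
\]
So $h$ is positive somewhere in $(\rho,R)$. Since $h_+$ is nonincreasing, we obtain $h(\rho)>0$, with $h\geq h(\rho)$ on $(0,\rho)$ and $h\leq h(\rho)$ on $(\rho,R)$. Therefore
\begin{equation}\label{e:cheb}
h(\rho)\,k(s)\geq h(s)\,k(s)\qquad\text{for }0<s<R .
\end{equation}

Next let $\tilde\varphi=\varphi-\varphi(0)z$. It satisfies the same equation as $\varphi$, is $C^1$ up to $0$, and vanishes at $0$. By Lemma \ref{l:origin}, $s^{d-1}k\to0$ and $s^{d-1}k'$ stays bounded as $s\to0$. Hence $[k,\tilde\varphi]\to0$ there. Using \eqref{e:cheb} and integrating over $(0,R)$, we find
\[
h(\rho)\,m(0,R)\geq\int_0^RkhQ\,s^{d-1}ds=[k,\tilde\varphi](R)=\varphi(R)-\varphi(0)z(R)>0 .\qedhere
\]
\end{proof}

\section{Tracking to the origin: completing the proof of Theorem \ref{t:1}}\label{s:track}

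We return to $\lambda>\mu$. As long as $v>0$, the component $u$ is a positive superposition of the functions $k_R$. Proposition \ref{p:mass} then keeps the trajectory in the half-space $\xi_-<0$, even after it has left $\mathcal T$.

\begin{Proposition}\label{p:rad}
Assume (a) or (b), and let $\ell=0$ and $\lambda>\mu$. The decaying solution satisfies $v>0$ and $[Q,v]<0$ on $(0,\infty)$. Moreover, $[Q,v]$ has a finite, strictly negative limit as $r\to0$.
\end{Proposition}

\begin{proof}
By \eqref{e:Qv},
\begin{equation}\label{e:M}
[Q,v](r)=-\lambda M(r),\qquad M(r):=\int_r^\infty Qu\,s^{d-1}ds .
\end{equation}
In terms of the solutions $k_\pm$ of Lemma \ref{l:inf},
\[
k_R(s)=\frac{k_+(R)k_-(s)-k_-(R)k_+(s)}{[k_-,k_+]} .
\]
Hence $k_R(s)=-k_s(R)$, and $|k_R(s)|\leq C(r)\,\re^{\sqrt\mu\,R}$ whenever $0<r\leq s\leq R$.

Fix $s>0$. The Wronskian $[k_s,u]$ has derivative $\lambda r^{d-1}k_sv$ and equals $u(s)$ at $r=s$. It vanishes at infinity because $\nu>\sqrt\mu$. Thus
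\[
u(s)=\lambda\int_s^\infty k_R(s)\,v(R)\,R^{d-1}dR .
\]
We insert this into \eqref{e:M}. The bound on $k_R$ and \eqref{e:asym} justify Fubini's theorem, which gives
\begin{equation}\label{e:key}
M(r)=\lambda\int_r^\infty m(r,R)\,v(R)\,R^{d-1}dR,\qquad r>0 .
\end{equation}

Let $(r_1,\infty)$ be the maximal interval on which $v>0$. There, $M>0$ by \eqref{e:key} and Proposition \ref{p:mass}, so $v/Q$ is decreasing. If $r_1>0$, then $v(r_1)>0$, which contradicts maximality. Hence $r_1=0$.

Finally, $M$ has a finite limit at $0$ by Lemma \ref{l:origin}. The integrand in \eqref{e:key} is positive, so Fatou's lemma gives
\[
M(0^+)\geq\lambda\int_0^\infty m(0,R)\,v(R)\,R^{d-1}dR>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
An embedded eigenvalue would give, for some $\ell\geq0$ and $\lambda>\mu$, a nonzero square-integrable solution of \eqref{e:ev} satisfying \eqref{e:reg}. By Lemma \ref{l:inf}, it is a multiple of the decaying solution. Proposition \ref{p:nonrad} excludes this for $\ell\geq1$, and Proposition \ref{p:rad} excludes it for $\ell=0$.
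\end{proof}

\section{Non-monotone nonlinearities: the outer profile}\label{s:outer}

We now prove Theorem \ref{t:2}. In Sections \ref{s:outer}--\ref{s:index} we take $V=0$, $\ell=0$, and $\lambda=2\mu$. We prescribe a decreasing profile $Q$ and define the nonlinearity on its range by
\begin{equation}\label{e:F}
F(Q^2)=\mu-\frac{\Delta Q}{Q}.
\end{equation}

Our profiles will have thin layers in which $P_+$ is large. To desingularize these layers we use the variables $\zeta=u/w$, $N=[w,u]$, $b=v/Q$, and $M=-[Q,v]/\lambda$. By \eqref{e:wu} and \eqref{e:Qv}, the system \eqref{e:ev} becomes
\begin{equation}\label{e:sys}
\begin{aligned}
\zeta'&=\frac{N}{r^{d-1}w^2},&\qquad N'&=r^{d-1}w\Big(\lambda Qb-\frac{d-1}{r^2}\,w\zeta\Big),\\
b'&=-\frac{\lambda M}{r^{d-1}Q^2},& M'&=-r^{d-1}Qw\zeta .
\end{aligned}
\end{equation}
The first line with $\lambda=0$ is equation \eqref{e:k}. No derivative of $w$ appears in \eqref{e:sys}. These variables therefore change little across a thin layer in which $w$ is bounded above and away from zero.

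For smooth profiles, $w$ is a positive zero mode of $L_+$ in the harmonics of degree one. Hence $L_+$ is nonnegative in all harmonics of degree $\ell\geq1$, and its kernel there is spanned by the $\partial_iQ$. The radial function $w(|x|)\in H^1(\R^d)$ makes the quadratic form of $L_+$ negative, by \eqref{e:Qw}. In view of \eqref{e:sturm}, we conclude that
\begin{equation}\label{e:crit}
\text{if $z$ has at most one zero, then $L_+$ has exactly one negative eigenvalue.}
\end{equation}

We need some Bessel functions. Let $j$ solve $\Delta j=-j$ with $j(0)=1$ and $j'(0)=0$, and let $\kappa_0$ be its first zero. Set $j_1=-j'$. Then $j_1>0$ on an interval $(0,\kappa_1)$ with $\kappa_1>\kappa_0$, and $j_1(s)\sim s/d$ as $s\to0$. Let $E_\mu$ be the positive decaying solution of $\Delta E=\mu E$ with $E_\mu(1)=1$. Then $\beta(\mu):=-E_\mu'(1)$ is positive and tends to $d-2$ as $\mu\to0$.

\begin{Lemma}\label{l:base}
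There are $\mu>0$, a smooth nondecreasing $F_0$ vanishing near $0$, and a smooth ground state $Q_0$ with the following properties.
\begin{enumerate}
\item[(i)] $Q_0=j(ar)$ for $r\leq\frac12$, with some $a>0$, and $Q_0$ is a multiple of $E_\mu$ for $r\geq2$.
\item[(ii)] The decaying solution $(u_0,v_0)$ for $\lambda=2\mu$ has $v_0>0$. As $r\to0$, it satisfies $M\to M_*>0$ and $r^{d-1}u_0'\to c_u>0$.
\item[(iii)] The solution $y_0$ of \eqref{e:k} which equals $E_\mu$ for $r\geq2$ has exactly one zero, and $r^{d-1}y_0'\to c_y>0$ as $r\to0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{A square well.} For small $\mu$, choose $a\in(0,\kappa_0)$ with $aj_1(a)/j(a)=\beta(\mu)$. Since $\beta$ is bounded, $a\leq a_1<\kappa_0$ uniformly in $\mu$. Let $Q=j(ar)$ for $r\leq1$ and $Q=j(a)E_\mu$ for $r\geq1$. This $C^1$ function is the positive eigenfunction of $-\Delta-G$ with eigenvalue $-\mu$, where $G=(a^2+\mu)\mathbf 1_{\{r<1\}}$.

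Consider \eqref{e:sys} for this profile. Since $w'=(G-\mu)Q-(d-1)w/r$, and $\zeta$ and $N$ are continuous, every solution satisfies
\begin{equation}\label{e:jump}
u'(1^-)-u'(1^+)=\theta\,u(1),\qquad \theta=\frac{a^2+\mu}{\beta(\mu)}\geq\frac{aj(a)}{j_1(a)}\geq\theta_0>0 .
\end{equation}
Here $\theta_0$ is independent of small $\mu$. The same jump condition holds for \eqref{e:k}.

The decaying solution is $u=v=E_{3\mu}$ for $r\geq1$. On $(0,1)$ we have $P_+=P_-=-a^2$, so $[Q,u]'=\lambda r^{d-1}Qv$. Therefore
\begin{equation}\label{e:cu}
\lim_{r\to0}r^{d-1}u'=\lim_{r\to0}[Q,u]=j(a)\big(\beta(\mu)-\beta(3\mu)+\theta\big)-2\mu\int_0^1Qv\,r^{d-1}dr .
\end{equation}
The integral is bounded uniformly in $\mu$ by Lemma \ref{l:origin}, and $\beta(\mu)-\beta(3\mu)\to0$. We fix $\mu$ so small that \eqref{e:cu} is positive.

The regular solution $z$ equals $Q>0$ on $(0,1]$. For $r>1$, \eqref{e:jump} gives $[z,E_\mu]=\theta j(a)>0$.

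\emph{Smoothing.} Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[1,\infty)$. For small $\delta_0>0$, set
\[
G_\tau(r)=(a^2+\mu)\,\chi\big((r-1-\tau)/\delta_0\big).
\]
Then $G_{-\delta_0}\leq G\leq G_{\delta_0}$. By continuity, there is $\tau\in[-\delta_0,\delta_0]$ for which the lowest eigenvalue of $-\Delta-G_\tau$ is $-\mu$. Let $Q_0$ be the eigenfunction with $Q_0(0)=1$.

As $\delta_0\to0$, we have $Q_0\to Q$ in $C^1([0,2])$. So $Q_0'<0$ for small $\delta_0$, and the coefficients of \eqref{e:sys} converge uniformly on $[\frac12,2]$. The strict inequalities found above therefore persist. That is, $r^{d-1}u_0'$ has a positive limit at $0$, $z>0$ on $[0,1+2\delta_0]$, and $[z,y_0]$ is a positive constant $c_y$.

For $r\geq1+2\delta_0$ we have $(z/E_\mu)'=-c_y/(r^{d-1}E_\mu^2)$. Hence $z$ has exactly one zero $r_z$, and $r_z>1+2\delta_0$. By \eqref{e:crit}, $Q_0$ is a ground state for the nonlinearity defined by $F_0(Q_0^2)=G_\tau$. This $F_0$ is smooth and nondecreasing, and it vanishes near $0$. Proposition \ref{p:rad} now gives the rest of (ii).

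Finally, $[z,y_0]=c_y$ and Lemma \ref{l:origin} give $r^{d-1}y_0'\to c_y$, so $y_0<0$ near $0$. The quotient $y_0/z$ is increasing on $(0,r_z)$, and $y_0=E_\mu>0$ on $[r_z,\infty)$. This proves (iii).
\end{proof}

We fix this profile and put $w_0=-Q_0'$. Define
\[
\Gamma(r)=\int_r^1s^{1-d}ds,\qquad \gamma=\gamma(\eps)=\eps^{d-2}\Gamma(\eps).
\]
Then $\gamma\to1/(d-2)$ as $\eps\to0$ if $d\geq3$, and $\gamma=\ln(1/\eps)$ if $d=2$. We write $X\asymp Y$ if $X/Y$ lies between two positive constants for all small $\eps$.

As $r\to0$, we have $u_0\sim-c_u\Gamma$, $y_0\sim-c_y\Gamma$, $v_0\sim\lambda M_*\Gamma$, $w_0\sim a^2r/d$, and $w_0'\to a^2/d$. At $r=\eps$, the variables of \eqref{e:sys} for the outer profile therefore satisfy
\begin{equation}\label{e:data}
-\zeta_0\asymp\eps^{1-d}\gamma,\qquad N_0\asymp\eps\gamma,\qquad b_0\asymp\eps^{2-d}\gamma,\qquad M_0=M_*+o(1),\qquad -\frac{y_0}{w_0}\asymp\eps^{1-d}\gamma .
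\end{equation}

\section{The rescaling chart and matching}\label{s:match}

\paragraph{The cap}
Let $A_0=\kappa_0M_*/j_1(\kappa_0)$. Let $D$ be a small closed disc centered at $(\kappa_0,A_0)$, on which $0<\kappa<\kappa_1$ and $A>0$. All estimates below are uniform on $D$. For $(\kappa,A)\in D$ and small $\eps$, set
\begin{equation}\label{e:eta}
\eta=\frac{\eps^2N_0(\eps)}{A\kappa\,j_1(\kappa)^2}\asymp\eps^3\gamma .
\end{equation}
Let $\chi_\delta$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $r\leq\eps$ and to $0$ for $r\geq\eps+\delta$. Define
\[
w(r)=\chi_\delta(r)\,\eta\,j_1(\kappa r/\eps)+(1-\chi_\delta(r))\,w_0(r),\qquad Q(r)=\int_r^\infty w(s)\,ds .
\]
For small $\delta$ we have $w>0$ on $(0,\infty)$. The profile $Q$ equals $Q_0$ for $r\geq\eps+\delta$. For $r\leq\eps$,
\begin{equation}\label{e:cap}
Q=Q(\eps)+\frac{\eta\eps}{\kappa}\big(j(\kappa r/\eps)-j(\kappa)\big),\qquad P_+=-\frac{\kappa^2}{\eps^2},\qquad P_-=\frac{\Delta Q}Q=O(\eps^2\gamma).
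\end{equation}
Thus $Q$ is smooth on $\R^d$. Formula \eqref{e:F} defines a function $F$ which vanishes near $0$. It is smooth up to $Q(0)^2$, since $\Delta Q$ is an affine function of $Q$ on the cap. We extend it to an element of $C_c^\infty((0,\infty))$.

\paragraph{Entry into the cap}
Let $(u,v)$ and $y$ be the solutions of \eqref{e:ev} and \eqref{e:k} for the new profile which agree with $(u_0,v_0)$ and $y_0$ for $r\geq\eps+\delta$. For fixed $\eps$, the coefficients of \eqref{e:sys} on $[\eps,\eps+\delta]$ are bounded independently of $\delta$ and of $(\kappa,A)$. We can therefore fix $\delta=\delta(\eps)\leq\eps$ so small that the following holds throughout this layer: each of $\zeta,N,b,M,Q$, and $y/w$ differs from its value at $r=\eps$ for the outer profile by a relative error of at most $\eps$. In particular, \eqref{e:data} holds for the new profile, and $y<0<v$ in the layer.

\paragraph{Rescaling chart}
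On the cap we use
\[
s=r/\eps,\qquad U(s)=\eps^du(\eps s),\qquad B(s)=\eps^{d-2}v(\eps s).
\]
By \eqref{e:cap}, the system \eqref{e:ev} becomes
\begin{equation}\label{e:inner}
\Delta U=-\kappa^2U+\lambda\eps^4B,\qquad \Delta B=\lambda U+\eps^2P_-B,\qquad 0<s\leq1,
\end{equation}
with $\eps^2P_-=O(\eps^4\gamma)$. At $s=1$ the two sets of variables are related by
\begin{gather*}
U=\eps^d\eta\,j_1(\kappa)\,\zeta,\qquad j_1(\kappa)U'-\kappa j_1'(\kappa)U=\eps^2N/\eta,\\
B=\eps^{d-2}Qb,\qquad QB'=-\lambda M-\eps\eta\,j_1(\kappa)B .
\end{gather*}
We combine these with \eqref{e:data}, \eqref{e:eta}, and $Q(\eps)\to1$. The decaying solution arrives at $s=1$ with the data
\begin{equation}\label{e:out}
-U_{\rm out}\asymp\eps^4\gamma^2,\qquad U'_{\rm out}=A\kappa j_1(\kappa)+o(1),\qquad B_{\rm out}\asymp\gamma,\qquad B'_{\rm out}=-\lambda M_*+o(1).
\end{equation}

\begin{Proposition}\label{p:match}
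For each small $\eps$ there is $(\kappa,A)\in D$ for which the decaying solution is regular at $r=0$. These parameters tend to $(\kappa_0,A_0)$ as $\eps\to0$, and $B\asymp\gamma$ uniformly on $[0,1]$.
\end{Proposition}

\begin{proof}
The regular solutions of \eqref{e:inner} are parametrized by $(U(0),B(0))$. They solve a Volterra equation, so they depend in $C^1([0,1])$ Lipschitz continuously on the coefficients.

First drop the two terms in \eqref{e:inner} which contain $\eps$. The linear map $(U(0),B(0))\mapsto(U'(1),B(1))$ is then triangular, with diagonal entries $-\kappa j_1(\kappa)$ and $1$. So it is invertible, and it remains uniformly invertible for small $\eps$.

Let $(U_{\rm in},B_{\rm in})$ be the regular solution of \eqref{e:inner} with $U_{\rm in}'(1)=U'_{\rm out}$ and $B_{\rm in}(1)=B_{\rm out}$. These data are $O(\gamma)$, and the dropped coefficients are $O(\eps^4\gamma)$. The dropped terms thus change the solution by $O(\eps^4\gamma^2)$. In $C^1([0,1])$ we obtain
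\begin{equation}\label{e:in}
U_{\rm in}=-Aj(\kappa s)+o(1),\qquad B_{\rm in}=B_{\rm out}+\frac{\lambda A}{\kappa^2}\big(j(\kappa s)-j(\kappa)\big)+o(1).
\end{equation}

The remaining mismatch is
\[
\Phi_\eps(\kappa,A)=\big(U_{\rm in}(1)-U_{\rm out},\ B'_{\rm in}(1)-B'_{\rm out}\big).
\]
It is continuous on $D$. By \eqref{e:out} and \eqref{e:in}, it converges uniformly to
\[
\Phi_0(\kappa,A)=\Big(-Aj(\kappa),\ \lambda\Big(M_*-\frac{Aj_1(\kappa)}\kappa\Big)\Big).
\]
The only zero of $\Phi_0$ in $D$ is $(\kappa_0,A_0)$. The Jacobian determinant there is $-\lambda A_0j_1(\kappa_0)^2/\kappa_0\neq0$. By stability of the Brouwer degree, $\Phi_\eps$ has a zero in $D$ for small $\eps$, and its zeros converge to $(\kappa_0,A_0)$.

At a zero of $\Phi_\eps$, the regular and decaying solutions have the same Cauchy data, so they coincide. Since $j(\kappa s)\geq j(\kappa)$ on $[0,1]$, the estimate $B\asymp\gamma$ follows from \eqref{e:in}.
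\end{proof}

For these parameters, $(u,v)$ is a smooth, exponentially decaying eigenfunction of $\cH$ with eigenvalue $-2\mu$. Then $(u,-v)$ is an eigenfunction with eigenvalue $2\mu$.

\section{Counting turns and completion of the proof of Theorem \ref{t:2}}\label{s:index}

It remains to show that the cap adds no turn to the regular solution $z$ of \eqref{e:k}. We use the parameters of Proposition \ref{p:match}.

\begin{Lemma}\label{l:index}
For small $\eps$, we have $z>0$ on $[0,\eps]$, and the constant $[z,y]$ is positive.
\end{Lemma}

\begin{proof}
On the cap, $z=j(\kappa r/\eps)$. Taking the Wronskian of $j(\kappa s)$ with $U$ in \eqref{e:inner} gives
\begin{equation}\label{e:jU}
j(\kappa)U'(1)+\kappa j_1(\kappa)U(1)=\lambda\eps^4\int_0^1j(\kappa s)B(s)\,s^{d-1}ds\asymp\eps^4\gamma ,
\end{equation}
where we used $\kappa\to\kappa_0$ and $B\asymp\gamma$. By \eqref{e:out}, $U'(1)\asymp1$ and $-U(1)\asymp\eps^4\gamma^2$. Hence
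\[
z(\eps)=j(\kappa)\asymp\eps^4\gamma^2 .
\]
In particular $j(\kappa)>0$. So $\kappa<\kappa_0$, and $z>0$ on $[0,\eps]$.

For the second claim we evaluate the algebraic identity
\begin{equation}\label{e:pl}
u\,[z,y]=z\,[u,y]+y\,[z,u]
\end{equation}
at $r=\eps$. Undoing the scaling in \eqref{e:jU} gives $[z,u](\eps)\asymp\eps^2\gamma$. By \eqref{e:data} and \eqref{e:eta}, we have $-y(\eps)\asymp\eps^{4-d}\gamma^2$.

Let $r_y$ be the zero of $y_0$. On $[\eps,r_y)$ we have $y<0<v$. Therefore
\[
[u,y](\eps)=\lambda\int_\eps^\infty yv\,r^{d-1}dr\leq\lambda\int_{r_y}^\infty y_0v_0\,r^{d-1}dr ,
\]
and the last integral does not depend on $\eps$. Inserting these bounds into \eqref{e:pl} gives, with constants $c,C>0$,
\[
u(\eps)\,[z,y]\leq C\eps^4\gamma^2-c\,\eps^{6-d}\gamma^3=\eps^4\gamma^2\big(C-c\,\Gamma(\eps)\big).
\]
Since $d\geq2$, we have $\Gamma(\eps)\to\infty$, so the right side is negative for small $\eps$. As $u(\eps)<0$, we conclude that $[z,y]>0$.
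\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Fix a small $\eps$. By Proposition \ref{p:match}, $\pm2\mu$ are eigenvalues of $\cH$. By Lemma \ref{l:index}, all zeros of $z$ lie in $(\eps,\infty)$, and at each of them
\[
-r^{d-1}z'y=[z,y]>0 .
\]
At a first zero $z'<0$, so $y>0$ there, and this zero lies beyond $r_y$. At a second zero we would have $z'>0$ and hence $y<0$, which is impossible beyond $r_y$. Thus $z$ has at most one zero. By \eqref{e:crit}, $L_+$ has exactly one negative eigenvalue, so $Q$ is a ground state.

Since $[z,y]\neq0$, the regular solution is not a multiple of the decaying one. Hence $L_+$ has no radial kernel, and $\ker L_+$ is spanned by the $\partial_iQ$.
\end{proof}

\section{Discussion and future directions}\label{s:disc}

\subsection{Spectral hypotheses in soliton dynamics}

For the ground states covered by Theorem \ref{t:1}, the absence of embedded eigenvalues no longer has to be assumed in results such as those of \cite{Cu,RSS,ES}. Other spectral hypotheses are not affected. We make no claim about eigenvalues in the gap $(-\mu,\mu)$, or about eigenvalues and resonances at $\pm\mu$. At those frequencies the second channel can also contain decaying solutions, so there is more than one line to track.

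\subsection{Competing nonlinearities}

For the cubic--quintic nonlinearity $F(t)=t-t^2$, condition (a) holds as long as $Q(0)^2\leq\frac12$. Proposition \ref{p:nonrad} uses no monotonicity of $F$ and no bound on the Morse index. For larger cubic--quintic solitons, only radial eigenfunctions therefore remain to be excluded.

The nonlinearity in Theorem \ref{t:2} agrees with a nondecreasing one, on the range of $Q^2$, outside an arbitrarily short interval near $Q(0)^2$. An extension of Theorem \ref{t:1} must thus use some information about $F$ near the top of the soliton.

\subsection{Other notions of ground state}

Two questions remain open. The first is whether the example of Theorem \ref{t:2} can be chosen to minimize the action globally. The second is whether a positive solution of Morse index two or more can have an embedded eigenvalue when $F$ is nondecreasing. For such solutions $k_R$ can make several turns, and the proof of Proposition \ref{p:mass} does not apply.

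\appendix
\section{Solutions near the origin}\label{a:origin}

\begin{Lemma}\label{l:origin}
Let $P$ be a continuous matrix function on $(0,1]$ with $|P|\leq C_0$, and let $\Delta f=Pf$. Set $\Gamma(r)=\int_r^1s^{1-d}ds$. Then
\[
r^{d-1}|f'(r)|+\frac{|f(r)|}{1+\Gamma(r)}\leq C\big(|f(1)|+|f'(1)|\big),\qquad 0<r\leq1,
\]
where $C$ depends only on $C_0$ and $d$. As $r\to0$, $r^{d-1}f'$ has a finite limit and $r^{d-1}f\to0$.
\end{Lemma}

\begin{proof}
Let $n(r)=\sup_{r\leq s\leq1}s^{d-1}|f'(s)|$. Then $|f(r)|\leq|f(1)|+\Gamma(r)n(r)$. Since $(r^{d-1}f')'=r^{d-1}Pf$, we have
\[
n(r)\leq|f'(1)|+C_0\int_r^1s^{d-1}\big(|f(1)|+\Gamma(s)n(s)\big)\,ds .
\]
The function $s^{d-1}\Gamma(s)$ is bounded and tends to $0$ as $s\to0$. Gronwall's inequality gives the stated bound. The two limits follow from this bound and the equation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} R.~Asad and G.~Simpson, Embedded eigenvalues and the nonlinear Schr\"odinger equation, \emph{J. Math. Phys.} 52 (2011), 033511.

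\bibitem{BL} H.~Berestycki and P.-L.~Lions, Nonlinear scalar field equations, I. Existence of a ground state, \emph{Arch. Rational Mech. Anal.} 82 (1983), 313--345.

\bibitem{BP} V.~S.~Buslaev and G.~S.~Perelman, Scattering for the nonlinear Schr\"odinger equation: states that are close to a soliton, \emph{St. Petersburg Math. J.} 4 (1993), 1111--1142.

\bibitem{CGNT} S.-M.~Chang, S.~Gustafson, K.~Nakanishi, and T.-P.~Tsai, Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007/08), 1070--1111.

\bibitem{CL} E.~A.~Coddington and N.~Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw--Hill, 1955.

\bibitem{CGP} C.~Collot, P.~Germain, and E.~Pacherie, Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states, arXiv:2503.02957.

\bibitem{Cu} S.~Cuccagna, Stabilization of solutions to nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 54 (2001), 1110--1145.

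\bibitem{ES} M.~B.~Erdo\u{g}an and W.~Schlag, Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II, \emph{J. Anal. Math.} 99 (2006), 199--248.

\bibitem{GKSV} R.~Goh, T.~J.~Kaper, A.~Scheel, and T.~Vo, Fronts in the wake of a parameter ramp: slow passage through pitchfork and fold bifurcations, arXiv:2212.09131.

\bibitem{KS} J.~Krieger and W.~Schlag, Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension, \emph{J. Amer. Math. Soc.} 19 (2006), 815--920.

\bibitem{K} M.~K.~Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, \emph{Arch. Rational Mech. Anal.} 105 (1989), 243--266.

\bibitem{LY} D.~Li and K.~Yang, The linearized cubic NLS has no embedded eigenvalue, preprint, 2025.

\bibitem{MS} J.~L.~Marzuola and G.~Simpson, Spectral analysis for matrix Hamiltonian operators, \emph{Nonlinearity} 24 (2011), 389--429.

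\bibitem{P} G.~Perelman, On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation, \emph{Ann. Henri Poincar\'e} 2 (2001), 605--673.

\bibitem{RSS} I.~Rodnianski, W.~Schlag, and A.~Soffer, Dispersive analysis of charge transfer models, \emph{Comm. Pure Appl. Math.} 58 (2005), 149--216.

\bibitem{Sch} W.~Schlag, Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 169 (2009), 139--227.

\bibitem{We} J.~Weidmann, \emph{Spectral Theory of Ordinary Differential Operators}, Lecture Notes in Math. 1258, Springer, 1987.

\bibitem{W} M.~I.~Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, \emph{SIAM J. Math. Anal.} 16 (1985), 472--491.

\end{thebibliography}

\end{document}
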